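# Bolthausen–Sznitman genealogies at the front of logistic branching random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ancestral lineages in a locally regulated population that expands into an empty one-dimensional habitat. For the logistic branching random walk with carrying capacity of order $N$, we prove that the genealogy of a sample from the front converges, on the time scale $(\log N)^3$, to the Bolthausen–Sznitman coalescent. This confirms for the model a conjecture of Brunet, Derrida, Mueller and Munier, including its constant. The competition kernel may have any shape, and the population behind the front need not be stable. The result also covers a lattice branching random walk with selection of the $N$ rightmost individuals. The proof uses a test function built from all translates of a travelling wave, in which the unknown position of the back of the front cancels.

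## 1 Introduction

In a spatial population with local regulation, ancestral lineages are random walks in an environment created by the population itself. For the logistic branching random walk of [BD07], in equilibrium and at high density, a lineage satisfies an annealed [BČD16] and a quenched [BDS24] central limit theorem. An expanding population should behave very differently. Occasionally one individual gets so far ahead that its descendants replace a positive fraction of the front, and then many lineages merge at once.

Brunet, Derrida, Mueller and Munier [BDMM06, BDMM07] conjectured that for noisy fronts of Fisher–KPP type the genealogy is the Bolthausen–Sznitman coalescent [BS98] on the time scale $(\log N)^3$. The closest rigorous result is that of Berestycki, Berestycki and Schweinsberg [BBS13], who replace the regulation by absorption at a deterministic line, so that individuals do not interact. The coalescent has also been obtained in exactly solvable models [BDMM07, CM17] and in a model of mutation and selection [S17]. For interacting Fisher–KPP fronts there are results on the speed [BG10, MMQ11, MP24, BCČ26] and on the fluctuations of the position [M16]. Bistable fronts have Kingman genealogies [EP22]. We know of no earlier proof of the conjecture for a locally regulated population.

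The difficulty is at the back of the front, where regulation removes individuals. Moving that place by a bounded distance has an effect of order one on the time scale $(\log N)^3$, and in the logistic model the dynamics there is not monotone and may be chaotic. We locate it only up to $(\log\log N)^2$, and show that the resulting error acts equally on all families.

Several ingredients are borrowed. The weights $e^y\sin(\pi y/L)$ and the comparison with branching walks in a strip come from [BrD97, BG10, BBS13, M16]. Multiplicative martingales built from travelling waves are classical [N88], and a non-linear wave serves as a weight in [H11]. The cancellation reflects the scale invariance of Neveu's branching process [BLG00].

## 2 Models and main results

We describe the logistic model, a model with selection, and a general model containing both. They share the following setting.

Let $p$ be a probability distribution on $\mathbb Z$ with finite support, such that the differences of its support points generate $\mathbb Z$. Let $z_+$ be the largest support point and assume
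$$1<m<1/p(z_+).$$
Put $\Psi(\beta)=\log\big(m\sum_zp(z)e^{\beta z}\big)$. Then $\Psi(\beta)/\beta$ has a unique minimiser $\gamma$ on $(0,\infty)$. We set
$$\sigma^2=\gamma^2\Psi''(\gamma),\qquad L=\log N,\qquad t_N=\frac{L^3}{\pi^2\sigma^2}.$$

Generation $n$ has $\eta_n(x)$ individuals at $x\in\mathbb Z$. Each individual at $x$ has a Poisson number of children at $x+z$, with mean $m\,\kappa(x;\eta_n)\,p(z)$, independently for all individuals and all $z$. The factor $\kappa\in[0,1]$ depends on $N$ and specifies the model. The initial population is finite, non-empty and independent of $N$.

Fix $t_0>0$, put $n_N=\lfloor t_0t_N\rfloor$ and condition on $\eta_{n_N}\not\equiv0$. For a sample of $k$ individuals from generation $n_N$, let $\Pi_N(t)$ be its partition according to ancestors in generation $n_N-\lfloor t\,t_N\rfloor$. Let $\Pi$ be the Bolthausen–Sznitman coalescent started from $k$ singletons: any given $j$ of $b$ blocks merge at rate $\int_0^1x^{j-2}(1-x)^{b-j}dx$. We write $\Pi_N\Rightarrow\Pi$ for convergence of the finite-dimensional distributions on $(0,t_0)$ as $N\to\infty$.

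### 2.1 Logistic branching random walk

Let $q\ge0$ have finite support and $q(0)>0$, and put
$$\kappa(x;\eta)=\Big(1-\frac1N\sum_yq(y-x)\eta(y)\Big)^+.$$
This is the model of [BD07, BDS24] with competition kernel $\lambda_{xy}=mq(y-x)/N$.

**Theorem 2.1 (Genealogy at the front).** *Fix $\alpha\in(0,1)$ and let $\alpha L\le\gamma d_N\le L+L^{1/3}$. Sample $k$ individuals uniformly from those within distance $d_N$ of the rightmost individual. Then $\Pi_N\Rightarrow\Pi$.*

The front has width about $L/\gamma$, so the sampling window may reach into the saturated region. Neither $m<3$ nor weak competition between different sites is required.

### 2.2 Selection of the rightmost individuals

Here only the $N$ rightmost individuals reproduce, and those at the cut-off site share the remaining places equally:
$$\kappa(x;\eta)=\min\Big\{1,\ \Big(N-\sum_{y>x}\eta(y)\Big)^+\Big/\eta(x)\Big\}.$$
The population sizes are those of the Brunet–Derrida $N$-branching random walk with Poisson offspring, observed before selection.

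**Theorem 2.2.** *For a uniform sample from the $N$ rightmost individuals, $\Pi_N\Rightarrow\Pi$.*

Ties are always broken uniformly at random.

### 2.3 General model

**Assumption 2.3 (Regulation).** There is $C_0$ such that, for all $N$, $x$ and $\eta$,

- (A1) $\kappa(x;\eta)\eta(x)\le C_0N$;
- (A2) $1-\kappa(x;\eta)\le C_0N^{-1}\sum_{y\ge x-C_0}\eta(y)$.

Both models above satisfy this assumption.

**Theorem 2.4 (General regulation).** *Let Assumption 2.3 hold, and let $M_N$ be a function of $\eta_{n_N}$. Suppose that, for some $\alpha\in(0,1)$ and with probability tending to one, $M_N\ge N^\alpha$ and there are at least $M_N$ individuals within distance $(L+L^{1/3})/\gamma$ of the rightmost one. Then $\Pi_N\Rightarrow\Pi$ for a uniform sample from the $M_N$ rightmost individuals.*

**Remark 2.5.** The constant in $t_N$ is the one predicted in [BDMM07]. Our results concern times of order $L^3$ after the founding of the population. We do not treat the stationary front, or the $N$-particle branching Brownian motion.

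**Outline and proof strategies.** We give the individuals neutral types and follow the type frequencies forwards in time. Section 3 shows that during a typical window of $L^{5/2}$ generations all types have the same profile, also at the back of the front. Section 4 introduces a test function whose expected increment is determined by the regulation, up to small errors. This identifies the generator of the frequencies. Section 5 passes to the genealogy by duality. Two auxiliary results are proved in the appendix.

## 3 The shape of the front

### 3.1 Notation and linear estimates

Put
$$H=\lceil(\log L)^2\rceil,\quad \ell=L+H^2,\quad D=L^{0.99},\quad T=\lceil L^{5/2}\rceil,\quad \tau=T/t_N.$$
A quantity is *negligible* if it is $O(L^{-A})$ for every $A$, as is $e^{-cH}$. Throughout, $N$ is large and the constants $c,C$ do not depend on $N$ or on the initial state of a window.

Let $S$ take the value $\gamma z-\Psi(\gamma)$ with probability $mp(z)e^{\gamma z-\Psi(\gamma)}$. It is bounded and centred, with variance $\sigma^2$.

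At $\beta=1$ the analytic function $\Psi(\gamma\beta)/\beta$ has derivative $0$ and second derivative $\sigma^2$. Apply the implicit function theorem to its imaginary part divided by $\operatorname{Im}\beta$. This gives $\beta'=O(L^{-2})$ such that its value at $1+\beta'+i\pi/\ell$ is a real number
$$v=\Psi(\gamma)-\delta,\qquad \delta=\frac{\pi^2\sigma^2}{2\ell^2}+O(L^{-4}).$$

The *position* of an individual at site $x$ in generation $n$ is $y=\gamma x-vn-b$, where $b$ is an *offset* to be chosen. Sums over $y$, and pairings $\langle\cdot,\cdot\rangle$, run over the positions possible in the generation concerned.

Define the kernel $P(y,y')=e^\delta\,\mathbb P(y+S+\delta=y')$. It acts on functions by $Pf$ and on measures by $\nu P$. By the choice of $v$,
$$\psi(y)=-\frac\ell\pi e^{\beta'y}\sin\frac{\pi y}\ell\qquad\text{satisfies}\qquad P\psi=\psi.$$
We also use
$$\zeta(y)=\frac L\pi\sin\frac{\pi|y|}L\,1_{[-L,0]}(y),\qquad \varrho=\frac{2\pi^2\gamma}{L^3}\,\zeta,\qquad \bar\psi(y)=\psi\big(y-\tfrac{H^2}2\big)1_{\{|y+L/2|<\ell/2\}}.$$
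Then $\langle\varrho,\zeta\rangle=1+O(1/L)$ and $|\bar\psi-\zeta|\le CH^2$. On $[-L-3H,3H]$ we have $P\bar\psi=\bar\psi$ and $\zeta\le C\bar\psi$. Finally, fix a smooth $\chi$ equal to $1$ on $(-\infty,-\frac34]$ and to $0$ on $[-\frac14,\infty)$.

The *reversed walk* $X$ has steps $-(S+\delta)$. Let $\vartheta$ be its exit time from an interval $I$ of length comparable to $D$. Then $\mathbb P(\vartheta>s)\le Ce^{-cs/D^2}$, so $\delta\,\mathbb E\vartheta=o(1)$. By optional stopping, if $X$ starts at distance $x$ from one end, then
$$\mathbb P(X\text{ leaves through the other end})=\frac{x+O(1)}{|I|+O(1)}.\tag{3.1}$$
If $f_n\ge0$ and $f_{n+1}\le f_nP+\epsilon$ on $I$, then iteration gives
$$f_n(y)\le \mathbb E_y\Big[e^{\delta(\vartheta\wedge s)}\big(f_{n-\vartheta\wedge s}(X_{\vartheta\wedge s})+s\epsilon\big)\Big],\tag{3.2}$$
where only the walk is averaged.

**Lemma 3.1 (Linear evolution in a strip).** *Let the endpoints of an interval $I$ be within $2H$ of $-L$ and $0$. Let $\nu_0\ge0$ be supported in $I$, and $\nu_{n+1}=1_I\,(\nu_nP)$. Write $|\nu|$ for the total mass, $Y=|\nu_0|$ and $Z=\langle\nu_0,\zeta\rangle$.*

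*(a) $|\nu_n|\le CL^{1/20}Y$ for all $n$.*

*(b) If $Y\le L^{-1/4}$ and $Z\le2$, then $\nu_n=Z\varrho+O(L^{-2.1})$ for $T/2\le n\le2T$.*

*(c) If moreover $Z\ge1/3$, then $\nu_n(y)\ge L^{-3}$ for $3T/4\le n\le 2T$ and all $y$ at distance at least $H$ from $I^c$.*

*Proof.* Let $n_0=\lfloor(\log L)/(20\delta)\rfloor$. In Section A.1 we show by Brownian approximation that
$$\nu_{n+n_0}=\langle\nu_n,\zeta\rangle\,\varrho+O\big(L^{-1.1}|\nu_n|\big).\tag{3.3}$$
The sequence $\langle\nu_n,\bar\psi\rangle$ is non-increasing, so $\langle\nu_n,\zeta\rangle\le C(Z+H^2Y)$. Also $|\nu_n|\le L^{1/20}Y$ for $n\le n_0$. Summing (3.3) over $I$ and iterating gives
$$|\nu_n|\le C(Z+H^2Y)/L+L^{1/20}2^{-\lfloor n/n_0\rfloor}Y.$$
Since $Z\le LY$, this proves (a).

Under the hypotheses of (b), the mass leaving $I$ up to time $2T$ is at most $Y+2\delta\sum_{n<2T}|\nu_n|\le CHL^{-1/5}$. Each unit of it lowers $\langle\nu_n,\bar\psi\rangle$ by at most $CH^2$. Hence $\langle\nu_n,\zeta\rangle=Z+O(H^3L^{-1/5})$. As $|\nu_n|\le C/L$ for $n\ge T/4$, (b) follows from (3.3).

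By (b), in case (c) we have $\nu_n\ge cDL^{-3}$ on $[-L+D,-D]$. By (3.1), the reversed walk from $y$ reaches this set within $L^2$ steps, without leaving $I$, with probability at least $cH/D$. This proves (c). ∎

### 3.2 One window

Let the individuals carry one of $J$ inherited types, which do not affect reproduction. Let $\eta_n^j(y)$ count those of type $j$ at position $y$, and put
$$\rho^j_n(y)=e^y\eta^j_n(y),\qquad \rho_n=\sum_j\rho_n^j,\qquad Y_n=|\rho_n|,\qquad Z_n^j=\langle\rho_n^j,\zeta\rangle,\qquad Z_n=\sum_jZ_n^j.$$
Writing $\kappa_n$ for the regulation factor as a function of position,
$$\rho^j_{n+1}=(\kappa_n\rho^j_n)P+\xi^j_{n+1}.\tag{3.4}$$
Given the past, the $\xi^j_{n+1}(y)$ are independent and centred, with variance $e^y((\kappa_n\rho_n^j)P)(y)$.

A generation, together with an offset, is *regular* if
$$\tfrac12\le Z_n\le2\qquad\text{and}\qquad Y_n\le L^{-1/4}.$$
In the rest of Section 3 we start at time $0$ from a regular generation. We write $Z^j=Z_0^j$, $Z=Z_0$ and $U_j=Z^j/Z$.

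**Lemma 3.2 (The profile).** *There is an event $G$, whose complement has negligible probability, on which the following hold for $1\le n\le2T$ and all $j,y$.*

- *(G1) $Y_n\le e^{H/2}$.*
- *(G2) $\sum_{y\le-L-r}\rho_n(y)\le e^{-r/2}$ for all integers $r\ge H$.*
- *(G3) $|\xi^j_n(y)|\le e^{y/2+H}$.*
- *(G4) $\rho_n^j\ge Z^j\varrho-CL^{-2.1}$ if $n\ge T/2$, and $\rho_n\ge L^{-4}$ on $[-L+3H,-2H]$ if $n\ge3T/4$.*

*Moreover, with $\mathbb E_G[\cdot]=\mathbb E[1_G\,\cdot]$,*
$$\mathbb E_G\big|\rho_n^j(y)-Z^j\varrho(y)\big|\le CL^{-2.1},\qquad T/2\le n\le2T.\tag{3.5}$$

*Proof. Upper bounds.* Let $I_+=(-L-H,H)$, and let $E_n$ be the event that no individual has been in $[H,\infty)$ up to time $n$. By (A1), the mass of $\kappa_n\rho_n$ to the left of $I_+$ is at most $Ce^{-H}$. By (3.4) and Lemma 3.1(a), $\mathbb E[\rho_n^j;E_n]$ is therefore bounded on $I_+$ by the linear solution started from $1_{I_+}\rho_0^j$, plus a negligible term.

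Also by (A1), $\mathbb E\rho_n(y)\le Ce^{y+L}$ for $n\ge1$. Markov's inequality gives (G2). It also follows that $\mathbb E[Y_n;E_n]\le C$. An individual in $[H,\infty)$ has mass at least $e^H$, so $\mathbb P(E_{2T}^c)\le CTe^{-H}$. The inequalities of Markov and Chebyshev now give (G1) and (G3).

*Lower bounds.* By (G1) and (A2),
$$1-\kappa_n(y)\le e^{-H}\qquad\text{for }y>-L+2H.\tag{3.6}$$
Construct the population by giving each individual Poisson numbers of potential children, with means $mp(z)$. Each potential child has a uniform variable and is born if this is at most the parent's $\kappa$.

Keep only the lines of descent which stay in $I_-=(-L+2H,-H)$ and whose uniform variables are at most $1-e^{-H}$. They form a branching random walk without interaction. By (3.6), it is contained in the true population on (G1).

Its mean is $(1-e^{-H})^n$ times the linear solution on $I_-$, and restricting $\rho_0^j$ to $I_-$ changes $Z^j$ by $O(HL^{-1/4})$. Iterate its version of (3.4), using $e^y\le e^{-H}$ and Lemma 3.1(a). This shows that its mass at any site has variance at most $L^3e^{-H}$. Chebyshev's inequality and Lemma 3.1(b),(c) give (G4).

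The upper bound on the mean and the pointwise lower bound (G4) together give (3.5). ∎

Summing (3.5), we obtain for $T/2\le n\le2T$
$$\mathbb E_G\sum_y\big|\rho_n^j-Z^j\varrho\big|\le CL^{-1.1},\qquad \mathbb E_GY_n\le C/L,\qquad \mathbb E_G|Z_n^j-Z^j|\le CL^{-0.1}.\tag{3.7}$$

**Lemma 3.3 (Regularity persists).** *With probability at least $1-CL^{-3/4}$, we have $|\log Z_T|\le\log L$, and generation $T$ is regular once the offset is increased by $\log Z_T$.*

*Proof.* On $G$ we have $Z_T\ge1/3$ by (G4). By (3.7), $Y_T\le L^{-1/4}/3$ with the stated probability, and then $Z_T\le LY_T\le L$. The change of offset divides all masses by $Z_T$. Since $\zeta$ is $1$-Lipschitz, the new value of $Z_T$ is $1+O(L^{-1/4}\log L)$. ∎

### 3.3 The back of the front

Let $\mathcal E=(-L-H,-L+2H]$ and
$$K_n=\sum_{y\in\mathcal E}(1-\kappa_n(y))\rho_n(y).$$
On $G$, the mass of $(1-\kappa_n)\rho_n$ outside $\mathcal E$ is negligible, by (G1), (G2) and (3.6).

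**Lemma 3.4 (Regulation is neutral).** *For $T\le n\le2T$,*
$$\mathbb E_G\Big(\sum_{\mathcal E}\rho_n-CH^2L^{-3}\Big)^+\le L^{-3.05},\qquad \mathbb E_G\sum_{\mathcal E}\big|\rho_n^j-U_j\rho_n\big|\le L^{-3.05}.\tag{3.8}$$
*Furthermore,*
$$\mathbb E_G\sum_{n=T}^{2T-1}K_n=(1+o(1))\,\tau Z.\tag{3.9}$$

*Proof.* The factor $\kappa_n\le1$ is the same for all types. By (3.4) and (G3), both $f_n=\rho_n$ and $f_n=|\rho_n^j-U_j\rho_n|$ therefore satisfy $f_{n+1}\le f_nP+e^{-L/3}$ on $(-L-H,-L+D)$.

Apply (3.2) with $y\in\mathcal E$ and $s=\lfloor L^2\rfloor$. Exits to the left contribute negligibly by (G2), and paths that have not exited do so by (G1). What remains is a combination of values of $f$ at positions $-L+D+O(1)$. Its weights are deterministic, with sum at most $CH/D$ by (3.1). At these positions $Z\varrho\le CDL^{-3}$. Now (3.5) gives (3.8), since $H^2D^{-1}L^{-2.1}=H^2L^{-3.09}$.

For (3.9), put $\chi_L=\chi(\cdot/L)$. Taylor's formula gives $P\chi_L-\chi_L=\delta\chi_L+\frac12\sigma^2\chi_L''+O(L^{-3})$. Hence, on $G$ and up to negligible terms,
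$$\langle\rho_{n+1}-\rho_n,\chi_L\rangle=\big\langle\rho_n,\delta\chi_L+\tfrac12\sigma^2\chi_L''\big\rangle-e^\delta K_n+O(L^{-3}Y_n).$$
Sum over $T\le n<2T$ and use (3.7). The left side has expectation $O(1/L)=o(\tau)$. On $(-L,0)$ we have $\frac12\sigma^2\zeta''=-(1+o(1))\delta\zeta$, and the slope of $\zeta$ at $-L$ is $1$. Integrating by parts twice gives
$$\big\langle\varrho,\delta\chi_L+\tfrac12\sigma^2\chi_L''\big\rangle=(1+o(1))\,\pi^2\sigma^2L^{-3}.$$
This proves (3.9). ∎

**Lemma 3.5 (Sampling).** *Fix $\alpha\in(0,1)$ and $k$, and let $T\le n\le2T$. With probability $1-o(1)$, generation $n$ has the following property. If $M\ge N^\alpha$ and the positions of the $M$ rightmost individuals are within $L+L^{1/3}$ of the largest, then the types of $k$ individuals sampled uniformly from these have law $U^{\otimes k}+o(1)$.*

*Proof. Step 1.* On $E_{n'}$, the conditional expected increment of $\langle\rho_{n'},\bar\psi\rangle$ is at most a negligible constant, by (A1) and $P\bar\psi=\bar\psi$. The initial value is $Z+O(H^2L^{-1/4})$. On $G$, the value is at least $Z-CL^{-0.1}$ throughout $[T/2,2T]$.

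Stop at the first time in $[T/2,2T]$ at which the value exceeds $Z+L^{-1/20}$, or when $E_{n'}$ fails. Optional stopping shows that such an excess has probability $O(L^{-1/20})$. Outside this event, (G4) implies
$$\big\langle|\rho_{n'}-Z\varrho|,\bar\psi\big\rangle\le CL^{-1/20}\qquad\text{for all }T/2\le n'\le2T.$$

*Step 2.* Let $y\in[-L+D,-\alpha L/2]$, $3T/4\le n'\le2T$ and $s=\lfloor D^2/H^2\rfloor$. Iterate (3.4) $s$ times, bounding $\kappa$ by $1$. Sites further than $D/2$ from $y$ contribute negligibly, by Hoeffding's inequality. So does the noise, by (G3). At the other sites $\bar\psi\ge cD$, and the local limit theorem gives $P^s\le CH/D$. Hence
$$\rho_{n'}(y)\le Z(\varrho P^s)(y)+CHD^{-2}L^{-1/20}=(1+o(1))Z\varrho(y).$$
Here we used that $\varrho(y)\ge cDL^{-3}$ and that $\varrho$ is $CL^{-3}$-Lipschitz. Together with (G4), this gives $|\rho^j_{n'}-U_j\rho_{n'}|\le\epsilon_N\rho_{n'}$ at all these times and positions, with deterministic $\epsilon_N\to0$.

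*Step 3.* The function $f=(|\rho^j-U_j\rho|-\epsilon_N\rho)^+$ satisfies $f_{n'+1}\le f_{n'}P+e^{-L/3}$ on $(-L-\sqrt L,-L+D)$. It vanishes at the right exit positions, and is at most $Ce^{-\sqrt L/2}$ at the left ones. Apply (3.2) with $s=\lfloor T/4\rfloor$. Since $T/D^2\ge L^{0.52}$, we get $f_n\le Ce^{-\sqrt L/2}$ on this interval.

By (G1) and (G4), the largest position lies in $[-3H,H]$. So the $M$ individuals have positions at least $-L-2L^{1/3}$. Call such a position *good* if $y\le-\alpha L/2$ and $\rho_n(y)\ge e^{-\sqrt L/4}$. At good positions the type proportions are $U+o(1)$, and the number of individuals tends to infinity.

Positions above $-\alpha L/2$ carry at most $e^{H/2}N^{\alpha/2}=o(M)$ individuals. The other positions that are not good lie below $-L+3H$, by (G4), and carry at most $CN\exp(2L^{1/3}-\sqrt L/4)$ individuals. They can be sampled only if $M\ge Ne^{-4H}$, again by (G4). So with probability $1-o(1)$ the whole sample comes from good positions. ∎

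## 4 Type frequencies

For a $C^2$ function $f$ on the simplex of probability vectors in $\mathbb R^J$, let
$$\mathcal Af(u)=\int_0^1\sum_ju_j\big[f((1-x)u+xe_j)-f(u)\big]\frac{dx}{x^2}.$$
This is the generator of the Fleming–Viot process dual to $\Pi$ [BLG03]. For $f(u)=u_{j_1}\cdots u_{j_k}$, the value $e^{t\mathcal A}f(u)$ is the probability that $1,\dots,k$ get the types $j_1,\dots,j_k$ when the blocks of $\Pi(t)$ get independent types with law $u$.

For $\theta\in[1,e]^J$, put $\varphi_\theta(u)=\log(\theta\cdot u)$. The identity $\int_0^1(\log(1+xr)-xr)x^{-2}dx=r-(1+r)\log(1+r)$ gives
$$\mathcal A\varphi_\theta(u)=-\sum_j\frac{u_j\theta_j}{\theta\cdot u}\log\frac{\theta_j}{\theta\cdot u}.\tag{4.1}$$

### 4.1 The test function

For $g\ge0$, define
$$\mathcal Tg(y)=\sum_zmp(z)\big(1-e^{-g(y+\gamma z-v)}\big).$$
For an individual at $y$, the expectation of $\exp(-\sum g)$, where the sum runs over its children, is $\exp(-\kappa\,\mathcal Tg(y))$. We need an approximate fixed point of $\mathcal T$. It is constructed in Section A.2.

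**Lemma 4.1 (An approximate travelling wave).** *There is a bounded non-decreasing function $g(y)=e^yh(y)\ge0$, depending on $N$, with the following properties.*

*(i) $|h(y+r)-\zeta(y)|\le CH^2$ for all $y$ and all $|r|\le2H$.*

*(ii) $h(y)=y+\ell+o(1)$, uniformly for $|y+L|\le4H$.*

*(iii) $|g-\mathcal Tg|\le Ce^y$ everywhere, and for $y\ge-\ell+C$,*
$$g(y)-\mathcal Tg(y)=L^{-2}e^y\Big(\sum_{i=1}^2\chi_i(y/L)\,\omega_i(y)+r_L(y)\Big).$$
*Here $r_L$ is uniformly bounded and tends to $0$ uniformly on $[-\ell+C,-\sqrt L]$. The functions $\chi_i$ and $\omega_i$ do not depend on $N$. The $\chi_i$ are bounded and Lipschitz. The $\omega_i$ are continuous and invariant under translation by the values of $S$.*

Shift the individuals of type $j$ by $\log\theta_j$ and integrate over the location of the wave:
$$V_n(a)=\sum_{j,y}\eta_n^j(y)\,g(y+\log\theta_j-a),\qquad R_n^\theta=\int_{\mathcal I}e^{-V_n(a)}\,da.$$
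Here $\mathcal I$ is any interval with $[-H,H]\subset\mathcal I\subset[-L^3,L^3]$. Put
$$\Phi_n=R_n^{(1,\dots,1)}-R_n^\theta.$$
Since $g$ is monotone and the shifts lie in $[0,1]$, we always have $0\le\Phi_n\le1$.

**Lemma 4.2 (Drift in one window).** *Starting from a regular generation, $\Phi_T=\varphi_\theta(U)+o(1)$ in probability, and*
$$\mathbb E[\Phi_{2T}-\Phi_T]=\tau\,\mathcal A\varphi_\theta(U)+o(\tau).$$

*Proof.* Define $V_n'$ like $V_n$, with $\kappa_n(y)\,\mathcal Tg$ in place of $g$. The conditional expectation of $e^{-V_{n+1}(a)}$ given the past is exactly $e^{-V_n'(a)}$. Up to a negligible error, therefore,
$$\mathbb E[R^\theta_{2T}-R^\theta_T]=\sum_{n=T}^{2T-1}\mathbb E_G\int_{\mathcal I}\big(e^{-V_n'(a)}-e^{-V_n(a)}\big)\,da.\tag{4.2}$$
From now on we work on $G$, with $T\le n<2T$.

*Step 1: the range of $a$.* Let $a\in[-\log H,H]$. The individuals in $[-3L/4,-L/4]$ give $V_n,V_n'\ge ce^{-a}$, by (G4), (3.6) and Lemma 4.1. By monotonicity, $V_n,V_n'\ge cH$ for $a\le-\log H$. For $a\ge H$, both are at most $CLe^{H/2-a}$. So only $a\in[-\log H,H]$ contributes non-negligibly, and we restrict to this range.

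*Step 2: freezing the exponent.* Put $V^*(a)=e^{-a}Z\,\theta\cdot U$. Lemma 4.1 and the remark before Lemma 3.4 give, up to negligible terms,
$$|V_n-V^*|\le Ce^{-a}\Big(\sum_j|Z_n^j-Z^j|+H^2Y_n\Big),\qquad |V_n-V_n'|\le Ce^{-a}\Big(H^2\sum_{\mathcal E}\rho_n+L^{-2}Y_n\Big).\tag{4.3}$$
For $A,B>0$ we have $\int_{\mathbb R}(e^{-Ae^{-a}}-e^{-Be^{-a}})\,da=\log(B/A)$. With (3.7), the first bound in (4.3) thus proves the assertion about $\Phi_T$.

By the mean value theorem,
$$e^{-V_n'}-e^{-V_n}=(V_n-V_n')\Big(e^{-V^*}+O\big(\epsilon_n\exp(-ce^{-a})\big)\Big),$$
where $\epsilon_n\in[0,1]$ does not depend on $a$ and $\mathbb E_G\epsilon_n\le CL^{-0.1}$. By (3.7) and (3.8), the last bracket in (4.3) is at most $CH^4L^{-3}$ plus a term with expectation $O(H^2L^{-3.05})$. The error term therefore contributes $o(L^{-3})$ per generation to (4.2). It remains to integrate $(V_n-V_n')e^{-V^*}$. We split
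$$g-\kappa\,\mathcal Tg=\kappa(g-\mathcal Tg)+(1-\kappa)g.$$

*Step 3: the error of the wave.* Consider the first part. By (G2), (3.7), (3.8) and Lemma 4.1(iii), we may replace $\kappa$ by $1$, replace $\rho_n^j$ by $Z^j\varrho$, and drop $r_L$. The cost is $e^{-a}o(L^{-3})$ in expectation.

The invariance of $\omega_i$ implies that $\omega_i(y+\log\theta_j-a)$ has the same value at all positions $y$ of generation $n$. This value is of the form $\omega_i(\delta n+\mathrm{const})$. Since $\omega_i$ is continuous and periodic, $\delta\to0$ and $\delta T\to\infty$, its average over the window tends to the mean of $\omega_i$, uniformly in the constant. Moreover, $L\langle\varrho,\chi_i((\cdot+\log\theta_j-a)/L)\rangle$ converges, uniformly in $a$ and $j$, to a limit that depends only on $i$.

Summed over $n$, the first part is thus $(C_*+o(1))TL^{-3}V^*(a)$, for a constant $C_*$. As $\int V^*e^{-V^*}da=1$, its contribution to (4.2) is $C_*TL^{-3}+o(\tau)$. The main term does not depend on $\theta$.

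*Step 4: the regulation.* In the second part only positions in $\mathcal E$ matter. By (3.8) we may replace $\rho_n^j$ by $U_j\rho_n$, at an expected cost of $Ce^{-a}H^2L^{-3.05}$. By Lemma 4.1(ii), this part then equals
$$e^{-a}\sum_j\theta_jU_j\Big[K_n'+\big(\log\theta_j-a+o(1)\big)K_n\Big],\qquad K_n'=\sum_{y\in\mathcal E}(1-\kappa_n(y))\rho_n(y)(y+\ell).$$
With Euler's constant $C_E$,
$$\int e^{-a}e^{-V^*}da=\frac1{Z\,\theta\cdot U},\qquad \int a\,e^{-a}e^{-V^*}da=\frac{\log(Z\,\theta\cdot U)+C_E}{Z\,\theta\cdot U}.$$
By (4.1), the integral of the second part against $e^{-V^*}$ is therefore
$$\frac{K_n'-(\log Z+C_E)K_n}{Z}-\frac{K_n}Z\big(\mathcal A\varphi_\theta(U)+o(1)\big).$$
The first fraction contains the unknown position of the back of the front. It does not depend on $\theta$, so it cancels in $\Phi$, as does the main term of Step 3. Summing the remaining term with (3.9) completes the proof. ∎

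### 4.2 Convergence of the frequencies

Start from a regular generation and update the offset at the times $T,2T,\dots$ as in Lemma 3.3. Let $i_*$ be the first $i$ such that the conclusion of that lemma fails at time $iT$. Let $U^{(i)}$ be the vector $(Z^j_{iT}/Z_{iT})_j$ for $i<i_*$, and an arbitrary probability vector afterwards.

**Proposition 4.3.** *Fix $t>0$. Then $\mathbb P(i_*\le t/\tau)\to0$. For every polynomial $f$,*
$$\mathbb Ef(U^{(i)})=e^{i\tau\mathcal A}f(U^{(0)})+o(1),$$
*uniformly in $i\le t/\tau$ and in the regular initial state.*

*Proof.* There are $O(L^{1/2})$ windows, so the first claim follows from Lemma 3.3. Define $\Phi_n$ using $\mathcal I=[-L^2,L^2]$ in the initial coordinates. Before $i_*$ the offset moves by at most $L$ in total, so Lemma 4.2 applies in each window. The sum
$$\sum_{i'<i}1_{\{i'<i_*\}}\big(\Phi_{(i'+2)T}-\Phi_{(i'+1)T}\big)$$
telescopes and is bounded by $1$ in absolute value. Taking expectations gives, for $f=\varphi_\theta$,
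$$\mathbb Ef(U^{(i)})-f(U^{(0)})=\tau\sum_{i'<i}\mathbb E\,\mathcal Af(U^{(i')})+o(1),\tag{4.4}$$
with the stated uniformity.

Since $\|\mathcal Af\|_\infty\le C\|f\|_{C^2}$, the functions satisfying (4.4) form a closed subspace of $C^2$. It contains the constants and all derivatives of $\varphi_\theta$ with respect to $\theta$ at $\theta=(2,\dots,2)$. These derivatives are non-zero multiples of the monomials, so (4.4) holds for all polynomials. Finally, $\mathcal A$ preserves the finite-dimensional space of polynomials of degree at most $k$. Gronwall's inequality in this space gives the claim. ∎

## 5 Proofs of the main results

We use three known facts about the branching random walk with $\kappa\equiv1$, started from one individual at $0$, with positions $y=\gamma x-\Psi(\gamma)n$. Their moment hypotheses hold because the offspring are Poisson and the steps are bounded.

- (F1) $\sum(-y)e^y$ converges almost surely to a limit $W$, which is positive on survival [BK04].
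- (F2) $\sqrt n\sum e^y$ converges in probability to a finite limit [AS14].
- (F3) $\mathbb E[W;W\le x]\sim\log x$ as $x\to\infty$ [BIM21].

*Proof of Theorem 2.4. Step 1: reaching a regular generation.* Construct the population inside the branching random walk of potential children. Let $n_1=\lfloor L^{2/3}\rfloor$. With probability $1-o(1)$, that walk has at most $N^{1/4}$ individuals up to time $n_1$. By (A2), with probability $1-o(1)$ none of them has been removed.

Choose the offset so that $y=\gamma x-\Psi(\gamma)n_1$. By (F2), $Y_{n_1}=O(L^{-1/3})$ in probability. In particular, with probability $1-o(1)$ all positions lie in $[-Cn_1,0)$, where $\zeta(y)=(1+o(1))|y|$. By (F1), on survival $Z_{n_1}$ converges in probability to a positive limit. After increasing the offset by $\log Z_{n_1}$, generation $n_1$ is therefore regular with probability $1-o(1)$ on survival.

By Proposition 4.3 and (G4), the population then survives until $n_N$ with probability $1-o(1)$. If the branching random walk dies out, so does the population. We may thus replace the conditioning by a start from a regular generation at time $n_1$. Call the times $n_1+iT$ *grid times*.

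*Step 2: labels.* Fix $0<t_1\le\dots\le t_r<t_0$. Choose grid times $n^{(i)}$ with $(n_N-n^{(i)})/t_N\to t_i$, and fix $J_0\in\mathbb N$. At time $n^{(i)}$, give each individual an independent uniform label in $\{1,\dots,J_0\}$, which its descendants inherit. The type of an individual is its list of labels.

In a regular generation each individual has $e^y\le L^{-1/4}$, and so contributes at most $L^{-1/4}\log L$ to $Z$. By Chebyshev's inequality, a labelling therefore splits each frequency into $J_0$ parts that are equal up to $o(1)$.

Apply Proposition 4.3 between the labelling times, and then up to the grid time in $(n_N-2T,n_N-T]$. From there apply Lemma 3.5. The joint law of the labels in the sample converges to the law obtained by alternating equal splitting with the semigroup $e^{t\mathcal A}$, and then sampling independently. By duality, this is the law obtained by giving independent uniform labels to the blocks of $\Pi(t_1),\dots,\Pi(t_r)$.

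In the population as well as in the limit, the partition of the sample by its $i$-th labels differs from the ancestral partition with probability at most $k^2/J_0$. Letting $J_0\to\infty$ gives joint convergence of the ancestral partitions at the chosen grid times.

An arbitrary time lies between two neighbouring grid times. By what we have just shown, the partitions at these two times agree with probability $1-o(1)$. Since ancestral partitions are monotone in time, the theorem follows. ∎

*Proof of Theorem 2.1.* Use the coordinates of the last window. By (G1), the sampling region contains all positions above $H-\alpha L$. By (G4), it contains at least $N^{\alpha/2}$ individuals. So Theorem 2.4 applies. ∎

*Proof of Theorem 2.2.* Let $C_1$ be a large constant. By (G4), at time $n_N-\lceil C_1H\rceil$ there are at least $Ne^{-4H}$ individuals at positions above $-L$.

If $[y,\infty)$ contains $M$ individuals, their children lie in $[y-C,\infty)$, and their number is Poisson with mean $m\min(M,N)$. Since $m>1$, with probability $1-o(1)$ generation $n_N$ has at least $N$ individuals above $-L-CH$. By (G1) it has none above $H$. So Theorem 2.4 applies with $M_N=N$. ∎

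## Appendix A: Detailed proofs of auxiliary results

### A.1 Proof of (3.3)

Let $\mathfrak q_t$ be the transition density of Brownian motion with variance $\sigma^2$, killed outside $(-L,0)$. We claim that the walk with steps $S+\delta$, started from $y\in I$, stays in $I$ for $n_0$ steps and ends at the lattice point $y'$ with probability
$$\gamma\,\mathfrak q_{n_0}(y,y')+O(L^{-6/5}).\tag{A.1}$$
By [KMT76], the walk can be coupled with the free Brownian motion so that they stay within distance $CH$ up to time $n_0$, except with negligible probability. This absorbs the drift, since $\delta n_0\le\log L$.

Suppose first that $y'$ is within $L^{4/5}$ of $-L$ or $0$. The reversed walk from $y'$ stays in $I$ for $n_0/2$ steps with probability $O(L^{-1/5})$. The transition probabilities over the remaining steps are $O(1/L)$. The same bounds hold for Brownian motion, so both sides are $O(L^{-6/5})$.

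Otherwise put $s=\lfloor L^{3/2}\rfloor$. Paths that meet the boundary during the last $s$ steps and end at $y'$ contribute negligibly. By the local limit theorem, the free $s$-step kernel is $\gamma$ times a Gaussian density, up to $O(1/s)$. This density is $O(s^{-1/2})$ and has Lipschitz constant $O(1/s)$.

Use the coupling for the first $n_0-s$ steps. If only one of the two processes is killed, then the Brownian maximum or minimum is within $CH$ of the boundary, which has probability $O(H/L)$. The total error is $O(H/s+H/(L\sqrt s))=O(HL^{-3/2})$. This proves (A.1).

Now multiply (A.1) by $e^{\delta n_0}\le L^{1/20}$ and use
$$\mathfrak q_t(y,y')=\frac2L\sum_{i\ge1}e^{-i^2\pi^2\sigma^2t/(2L^2)}\sin\frac{i\pi y}L\sin\frac{i\pi y'}L.$$
The first term gives $\zeta(y)\varrho(y')+O(H^3L^{-2})$, and the others give $O(L^{-1-3/20})$. This proves (3.3). ∎

### A.2 Proof of Lemma 4.1

*The critical wave.* With $W$ from (F1), put $w(y)=-\log\mathbb E\exp(-e^yW)$. This function is smooth, with $w'>0$, and is concave as a function of $e^y$. It is bounded and Lipschitz, because $\mathbb P(W=0)>0$. By (F3), $w(y)\sim w'(y)\sim|y|e^y$ as $y\to-\infty$.

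Put $Af(y)=\sum_zmp(z)f(y+\gamma z-\Psi(\gamma))$ and $Q(x)=x-1+e^{-x}$. Decomposing $W$ at the first generation gives $w=Aw-AQ(w)$. Note that $\mathcal Tg(y)=(Ag-AQ(g))(y+\delta)$.

*Its tail.* Put $\omega(y)=e^{-y}w(y)+y$. Both $f=\omega$ and $f=\omega'$ are $o(|y|)$ at $-\infty$ and satisfy $\mathbb Ef(y+S)-f(y)=O(y^2e^y)$ for $y\le-1$.

Let $y<y_0<-1$, and run the walk with steps $S$ from $y$ until it exceeds $y_0$. Stop it also below $-B$, and let $B\to\infty$. It gets there first with probability $O(1/B)$, so this boundary term vanishes. Its expected time in $[y_0-r-1,y_0-r]$ before exceeding $y_0$ is at most $C(1+r)$. Thus $f(y)$ equals the expected value of $f$ at the first position above $y_0$, up to $O(y_0^2e^{y_0})$.

If $S$ is non-arithmetic, that position converges in law as $y\to-\infty$, by the renewal theorem. If $S$ is arithmetic, it converges along each coset of the span, uniformly in the coset. Letting $y_0\to-\infty$, we obtain a $C^1$ function $\tilde\omega$, invariant under translation by the values of $S$, such that
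$$\omega-\tilde\omega\to0\quad\text{and}\quad\omega'-\tilde\omega'\to0\qquad\text{at }-\infty.$$
A more general expansion of this kind is proved in [BIM21].

*Gluing.* Define $g=w$ on $(0,\infty)$, $g=0$ on $(-\infty,-\ell+1)$, and
$$g(y)=e^y\big(\psi(y)+\omega(y)-\tilde\omega(y)\chi(y/L)\big)\qquad\text{on }[-\ell+1,0].$$
Properties (i) and (ii) are immediate.

To check monotonicity, fix a large constant $C_2$. On $[-C_2,0]$ we have $g'=w'+O(L^{-2})>0$. On $[-3L/4,-C_2]$ we have $e^{-y}g'=\psi+O(1)>0$. On $[-\ell+1,-3L/4]$ we have $e^{-y}g'=\psi+\psi'+o(1)>0$. Finally, $g$ is continuous at $0$ and jumps upwards at $-\ell+1$.

It remains to prove (iii). For $y\le-\ell+C$, both $g$ and $\mathcal Tg$ are $O(e^y)$. For $y\ge-C$ we have $g=w+O(L^{-2})$ and $\mathcal Tw=w(\cdot+\delta)$, so $g-\mathcal Tg=O(L^{-2})$.

For the remaining $y$, write $g=e^y\psi+g_1-g_2$, with $g_1=e^y\omega$ and $g_2=e^y\tilde\omega\,\chi(\cdot/L)$. The term $e^y\psi$ is invariant under $f\mapsto Af(\cdot+\delta)$. Since $ye^y$ is invariant under $A$, we have $Ag_1=g_1+AQ(w)$. The invariance of $\tilde\omega$ gives
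$$Ag_2=g_2+\frac{\sigma^2}{2L^2}\,e^y\,\tilde\omega\,\chi''(\cdot/L)+O(e^yL^{-3}).$$
Moreover $|g-w|\le Ce^y(1+|y|)^3L^{-2}$, so $|Q(g)-Q(w)|\le Ce^{2y}(1+|y|)^4L^{-2}$. Collecting terms and using $\delta L^2\to\pi^2\sigma^2/2$,
$$L^2e^{-y}(g-\mathcal Tg)(y)=-\frac{\pi^2\sigma^2}2\big(1-\chi(y/L)\big)(\tilde\omega+\tilde\omega')(y)+\frac{\sigma^2}2\chi''(y/L)\,\tilde\omega(y)+r_L(y).$$
Here $r_L$ is bounded and tends to $0$ uniformly for $y\le-\sqrt L$. This proves (iii). ∎
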